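\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Isoperimetric gap conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\asrk}{asrk}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

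\title{The Isoperimetric Gap above the Asymptotic Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isoperimetric gap conjecture, which goes back to Gromov, predicts that in a Hadamard space every cycle of dimension at least the asymptotic rank has a filling of linearly bounded mass. We show that this is false. For each \(k\ge2\) there is a proper \((k+1)\)-dimensional Hadamard space of asymptotic rank two with \(k\)-cycles of arbitrarily large mass \(M\) whose fillings all have mass at least \(cM\log M\). We also show that the conjecture fails only by a power of the logarithm. In any Hadamard space of asymptotic rank at most \(k\), every \(k\)-cycle of mass \(M\) has a filling of mass at most \(CM\log^{2k+2}(2+M)\). No assumption of finite dimension, local compactness or symmetry is needed.
\end{abstract}
\maketitle

\section{Introduction}

An isoperimetric inequality bounds the least mass \(\Fill(Z)\) of a surface with boundary \(Z\) in terms of the mass \(\M(Z)\). For \(k\)-dimensional cycles in Euclidean space, Federer and Fleming \cite{FF} proved that \(\Fill(Z)\le C\,\M(Z)^{1+1/k}\). Gromov \cite{Gr83} extended this to Hadamard manifolds, and Wenger \cite{We05} to all Hadamard spaces, that is, complete CAT(0) spaces. The exponent cannot be lowered if the space contains a flat of dimension \(k+1\). In hyperbolic space, by contrast, the cone over a cycle is already a filling of linearly bounded mass.

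Gromov \cite[\S6.B\(_2\)]{Gr93} conjectured that nothing happens in between: the inequality should become linear as soon as \(k\) reaches the dimension of the largest flat. For example, the product of two hyperbolic planes has a quadratic inequality for curves and a linear one for surfaces. Gromov considered spaces with a cocompact isometry group. The asymptotic rank of Wenger \cite{We11} equals the dimension of the largest flat in that case and is defined for every metric space. It leads to the form in which the problem has been studied recently \cite{LSU,Pe}.

\begin{conj}
If \(X\) is a Hadamard space of asymptotic rank at most \(k\), where \(k\ge 1\), then \(\Fill(Z)\le C\,\M(Z)\) for all integral \(k\)-cycles \(Z\) in \(X\).
\end{conj}

In this paper we disprove this statement, and we prove that it becomes true in full generality when a power of \(\log\M(Z)\) is inserted on the right.

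\subsection{Recent history and current developments}

For \(k=1\) the conjecture is the linear isoperimetric inequality of Gromov hyperbolic spaces. It holds in all dimensions for symmetric spaces \cite{Le} and homogeneous Hadamard manifolds \cite{Is}, and Lang \cite{La} proved linear inequalities for hyperbolic groups. To our knowledge, the best bound that applies to all cycles and all Hadamard spaces is the following.

\textbf{Theorem} (Wenger \cite{We11}). If \(X\) is a Hadamard space of asymptotic rank at most \(k\), then \(\Fill(Z)=o(\M(Z)^{1+1/k})\) as \(\M(Z)\to\infty\).

Stronger bounds have required a restriction on the cycle or on the space. Goldhirsch and Lang \cite{GL} proved the linear inequality in proper spaces for cycles with bounded density ratios. Dru\c{t}u, Lang, Papasoglu and Stadler \cite{DLPS} obtained every exponent \(1+\delta\) for Lipschitz \(2\)-spheres in proper spaces of rank two. Lang, Stadler and Urech \cite{LSU} obtained these exponents for general cycles in rank two, assuming that the space has finite asymptotic Nagata dimension. Under the same assumption Peteranderl \cite{Pe} recently proved the linear inequality in every rank. His is the work closest to ours.

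\subsection{Advances in this paper}

\subsubsection{\textbf{A counterexample}}
The conjecture fails for every \(k\ge2\), already in a proper space of topological dimension \(k+1\) and asymptotic rank two (Theorem \ref{thm:lower}). In particular, the hypothesis on Nagata dimension in \cite{Pe} cannot be removed, nor replaced by finite topological dimension.

\subsubsection{\textbf{A gap theorem for arbitrary spaces}}
Theorem \ref{thm:upper} improves Wenger's bound to \(\M(Z)\) times a power of \(\log\M(Z)\), with no further hypothesis. It holds in every complete metric space with a conical bicombing. Thus the predicted gap between Euclidean and linear behavior does exist, but its lower end lies slightly above linear.

\subsubsection{\textbf{What remains open}}
Our examples are neither cocompact nor smooth. We do not decide whether the linear inequality holds for cocompact spaces, which was Gromov's original setting, or for Hadamard manifolds. For both classes we prove it up to a power of the logarithm. Nor do we find the best power: its infimum lies between \(1\) and \(2k+1\).

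\subsection{Methods}

Our argument resembles the treatment of the anisotropic Plateau problem by Harrison and Pugh \cite{HP}. Following an idea of Reifenberg \cite{Re}, they replace a minimizing sequence by one with uniform lower bounds on density ratios. They then apply cone constructions and Federer--Fleming projections to the members of that sequence, and exclude any behavior which would make the projected surfaces too cheap. Our proof has two analogous steps. Here the lower density bound has a new role: it shows that a nearly minimal filling is covered by a number \(N\) of balls of fixed radius which is polynomial in \(\M(Z)\). We obtain the bound from Ekeland's principle, as in \cite{AK,We05}.

A general Hadamard space has no grid to project onto. We build one from the centers of the \(N\) balls, using the randomly shifted Voronoi partitions of Miller, Peng and Xu \cite{MPX}. Random partitions were used for Lipschitz extension in a similar spirit by Lee and Naor \cite{LN}. The constants of the resulting projection involve only \(\log N\), and no dimension of the space.

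The idea of projecting a nearly minimal filling to a nerve and refilling each simplex more cheaply is Peteranderl's \cite{Pe}. Since our projection loses a power of \(\log N\), we need the refilling to save a power of the size of the simplex. We derive this saving from metric differentiation \cite{Ki}.

The counterexample is made of truncated Euclidean cones over hyperbolic manifolds. Cones over graphs of large girth were used by Gromov and by Kondo \cite{Ko} to place expanders in Hadamard spaces.

\section*{Notation}
Throughout, \(k\ge1\) is fixed and \(n=k+1\). The letters \(c\) and \(C\) denote positive constants which depend only on \(k\), unless we say otherwise.
\begin{itemize}
\item \(B(x,r)\) is the closed ball of radius \(r\) about \(x\);
\item \(\I_m(X)\) is the group of integral \(m\)-currents in \(X\), in the sense of \cite{AK};
\item \(\M(T)\), \(\|T\|\) and \(\spt T\) are the mass, mass measure and support of \(T\);
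\item \(\Fill(Z)=\inf\{\M(S):S\in\I_{m+1}(X),\ \p S=Z\}\) for a cycle \(Z\in\I_m(X)\);
\item \(Q=[0,1]^n\), and \(\cur{Q}\) is the current it defines;
\item \(2P\) is the cube concentric with the cube \(P\) and with twice its side.
\end{itemize}

\section{Definitions and Main Results}

\begin{defn}
A \emph{\textbf{conical bicombing}} on a metric space \(X\) assigns to each pair of points a constant speed geodesic \(t\mapsto[x,y]_t\), \(t\in[0,1]\), from \(x\) to \(y\), in such a way that
\[
d([x,y]_t,[x',y']_t)\le(1-t)\,d(x,x')+t\,d(y,y').
\]
\end{defn}

Taking \(x'=y'\) shows that balls are convex for these geodesics.

\begin{defn}\label{def:rank}
The \emph{\textbf{asymptotic rank}} \(\asrk X\) is the supremum of the integers \(m\) for which there exist a norm \(\|\cdot\|\) on \(\R^m\), numbers \(r_i\to\infty\) and maps \(f_i:[0,1]^m\to X\) such that \(r_i^{-1}d(f_i(x),f_i(y))\to\|x-y\|\) uniformly.
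\end{defn}

This is one of the equivalent definitions in \cite[\S3]{We11}. Our main results are the following two theorems.

\begin{thm}\label{thm:upper}
Let \(X\) be a complete metric space with a conical bicombing, and suppose \(\asrk X\le k\). For every \(q>2k+1\) there is a constant \(C=C(X,k,q)\) such that every cycle \(Z\in\I_k(X)\) satisfies
\[
\Fill(Z)\le C\,\M(Z)\log^q\bigl(2+\M(Z)\bigr).
\]
\end{thm}

\begin{thm}\label{thm:lower}
For every \(k\ge2\) there exist a proper Hadamard space \(X\) of topological dimension \(k+1\) with \(\asrk X=2\), and cycles \(Z_j\in\I_k(X)\) with \(\M(Z_j)\to\infty\), such that
\[
\Fill(Z_j)\ge c\,\M(Z_j)\log\M(Z_j).
\]
\end{thm}

Let \(\mathrm{FV}(v)\) be the supremum of \(\Fill(Z)\) over \(k\)-cycles of mass at most \(v\). Wenger \cite[Theorem 1.2]{We11} showed that \(\mathrm{FV}(v)\) is not \(o(v^{1+1/k})\) when \(\asrk X>k\). So Theorem \ref{thm:upper} has a consequence which does not mention the rank.

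\begin{cor}
If a Hadamard space satisfies \(\mathrm{FV}(v)=o(v^{1+1/k})\) as \(v\to\infty\), then it satisfies \(\mathrm{FV}(v)=O(v\log^{2k+2}v)\).
\end{cor}

\begin{examples}
Hadamard spaces, convex subsets of Banach spaces and injective metric spaces all carry conical bicombings \cite{DL}. If a group acts geometrically on a proper Hadamard space \(X\), then \(\asrk X\) is the largest dimension of a flat in \(X\) \cite{Kl,We11}. Theorem \ref{thm:upper} therefore applies to every such space in all dimensions from that one upward.
\end{examples}

\subsection{Facts about currents}\label{sub:facts}
Until the end of \S\ref{sec:min}, \(X\) is a complete metric space with a conical bicombing. We use the following standard facts.

\textbf{Slices} \cite[\S5]{AK}. Let \(T\in\I_m(X)\) and let \(u:X\to\R^j\) be Lipschitz, with \(j\le m\). For almost every \(y\) the slice \(\langle T,u,y\rangle\in\I_{m-j}(X)\) is defined and is supported in \(\spt T\cap u^{-1}(y)\). As measures,
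\begin{equation}\label{eq:coarea}
\int\|\langle T,u,y\rangle\|\,dy\le\Lip(u_1)\cdots\Lip(u_j)\,\|T\|.
\end{equation}
For almost every \(y\), slicing commutes with restriction to a given Borel set and can be done one coordinate at a time. Applying a linear map of determinant \(\pm1\) to \(u\) and \(y\) multiplies the slice by that determinant. If \(j<m\), then \(\p\langle T,u,y\rangle=(-1)^j\langle\p T,u,y\rangle\). If \(j=1\), then \(T\res\{u>y\}\) is integral and
\begin{equation}\label{eq:half}
\p(T\res\{u>y\})=(\p T)\res\{u>y\}-\langle T,u,y\rangle .
\end{equation}

\textbf{Cones} \cite[\S2]{We05}. If \(T\in\I_m(X)\) is supported in \(B(p,R)\), let \(\cC_pT\) be the image of \([0,1]\times T\) under \((t,x)\mapsto[p,x]_t\). It depends linearly on \(T\), and
\begin{equation}\label{eq:cone}
\M(\cC_pT)\le(m+1)R\,\M(T),\qquad \p\,\cC_pT=T-\cC_p\p T .
\end{equation}
The second formula holds also for \(m=0\) and \(m=-1\) under the following conventions, which we use in \S\ref{sub:proj}: \(\I_{-1}(X)=\Z\), the boundary of a \(0\)-current is its total multiplicity, and \(\cC_p1=\cur{p}\).

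\textbf{The Euclidean inequality} \cite{We05}. For \(m\ge1\) there is \(\kappa_m\) such that every cycle \(T\in\I_m(X)\) satisfies
\begin{equation}\label{eq:iso}
\Fill(T)\le\kappa_m\M(T)^{1+1/m}.
\end{equation}

\textbf{Ekeland's principle} \cite{Ek}. The integral currents with a given boundary form a complete metric space for the distance \(\M(T-T')\). Let \(F\ge0\) be a continuous function on this space. Given \(T_0\) and \(\delta>0\), there is \(T\) with \(F(T)\le F(T_0)\) such that \(F(T)\le F(T')+\delta\,\M(T-T')\) for all \(T'\).

\section{Constructions}

The cost of refilling a simplex of size \(D\) will be measured by
\[
\varphi(D)=\sup\bigl\{\Fill(\p f_\#\cur{Q}):\ f:Q\to X\text{ is \(D\)-Lipschitz}\bigr\}.
\]
Since \(f_\#\cur{Q}\) is itself a filling, \(\varphi(D)\le D^n\).

\subsection{A random Federer--Fleming projection}\label{sub:proj}

Fix points \(p_1,\dots,p_N\in X\) and \(\e>0\). Let \(\gamma_1,\dots,\gamma_N\) be independent random variables with density \(\rho(t)=e^{-t}1_{\{t\ge0\}}\), and put
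\[
g_i(x)=\e\,d(x,p_i)-\gamma_i .
\]
The sets on which a given \(g_i\) is smallest partition \(X\). We cut a current \(T\in\I_m(X)\) along the faces of this partition. For a tuple \(\sigma=(i_0,\dots,i_j)\) of distinct indices with \(j\le m\), set
\[
T_\sigma=\bigl\langle T,\,(g_{i_1}-g_{i_0},\dots,g_{i_j}-g_{i_0}),\,0\bigr\rangle\res\{g_l>g_{i_0}\text{ for all }l\notin\sigma\}.
\]
When \(j=0\) no slice is taken. The slice is that of a fixed Lipschitz map at the random value \((\gamma_{i_a}-\gamma_{i_0})_{a=1}^j\), so it is defined almost surely. Write \(\sigma l\) for \((i_0,\dots,i_j,l)\), and let \(\Sigma_j\) be the set of increasing tuples with \(j+1\) entries.

\begin{lem}\label{lem:pieces}
Almost surely, \(T_\sigma\) is an integral current which depends on \(\sigma\) in an alternating way, and \(\sum_iT_{(i)}=T\). On \(\spt T_\sigma\) we have \(g_i=\min_lg_l\) for all \(i\in\sigma\). If \(j<m\), then
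\begin{equation}\label{eq:pieces}
\p T_\sigma=(-1)^j(\p T)_\sigma-\sum_{l\notin\sigma}T_{\sigma l}.
\end{equation}
\end{lem}

\begin{proof}
A permutation of \(\sigma\) changes the slicing map by a linear map whose determinant is the sign of the permutation. The functions \(g_i\), \(i\in\sigma\), agree on the slice, so the restriction is unaffected. This proves the alternation and the statement about supports. Almost surely the sets \(\{g_i=g_l\}\), \(i\ne l\), are \(\|T\|\)-null, and so \(\sum_iT_{(i)}=T\).

The slice depends only on the \(\gamma_i\) with \(i\in\sigma\). It is then restricted to the sets \(\{\e\,d(\cdot,p_l)-g_{i_0}>\gamma_l\}\), each of which has its own parameter \(\gamma_l\). Applying \eqref{eq:half} to these sets one at a time shows that \(T_\sigma\) is integral and gives \eqref{eq:pieces}.
\end{proof}

The next estimate is independent of \(N\). This is what allows us to dispense with any notion of dimension.

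\begin{lem}\label{lem:mean}
For \(0\le j\le m\), we have \(\mathbb{E}\sum_{\sigma\in\Sigma_j}\M(T_\sigma)\le(2\e)^j\M(T)\).
\end{lem}

\begin{proof}
Fix \(\sigma\), and condition on \(\gamma_{i_0}\) and on the \(\gamma_l\) with \(l\notin\sigma\). This determines the set \(E=\{g_l>g_{i_0}\text{ for all }l\notin\sigma\}\) and the \(2\e\)-Lipschitz functions \(u_a=\e\,d(\cdot,p_{i_a})-g_{i_0}\) for \(1\le a\le j\). We have \(T_\sigma=\langle T,u,(\gamma_{i_1},\dots,\gamma_{i_j})\rangle\res E\). Since \(u=y\) on the slice at \(y\), \eqref{eq:coarea} bounds the conditional expectation of \(\M(T_\sigma)\) by
\[
(2\e)^j\int_E\ \prod_{a=1}^j\rho(u_a(x))\,d\|T\|(x).
\]
Now \(\rho(t)\le\mathbb{P}(\gamma_{i_a}>t)\) for all real \(t\), and \(\gamma_{i_a}>u_a(x)\) means that \(g_{i_a}(x)<g_{i_0}(x)\). By independence,
\[
\mathbb{E}\,\M(T_\sigma)\le(2\e)^j\int\mathbb{P}\bigl(g_{i_a}(x)<g_{i_0}(x)<g_l(x)\text{ for all }1\le a\le j,\ l\notin\sigma\bigr)\,d\|T\|(x).
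\]
On this event \(\sigma\) indexes the \(j+1\) smallest of the numbers \(g_i(x)\). For fixed \(x\), the events belonging to different \(\sigma\in\Sigma_j\) are therefore disjoint, and their probabilities sum to at most one.
\end{proof}

\begin{lem}[Projection and refilling]\label{lem:proj}
Suppose \(S\in\I_n(X)\) is supported in a union of \(N\ge1\) balls of radius \(3\). Let \(Z=\p S\) and \(\Lambda=\log(4N)\). Then for every \(D\ge6\Lambda\),
\[
\Fill(Z)\le C\,D\,\Lambda^k\,\M(Z)+C\,(\Lambda/D)^n\,\varphi(2nD)\,\M(S).
\]
\end{lem}

\begin{proof}
Let \(p_1,\dots,p_N\) be the centers of the balls and take \(\e=2\Lambda/D\). The probability that some \(\gamma_i\) exceeds \(\Lambda\) is at most \(1/4\). By Lemma \ref{lem:mean} and Markov's inequality, there is an outcome for which Lemma \ref{lem:pieces} holds for \(Z\) and \(S\), all \(\gamma_i\le\Lambda\), and
\begin{equation}\label{eq:outcome}
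\sum_{\sigma\in\Sigma_j}\M(Z_\sigma)\le C\e^j\M(Z)\quad(0\le j\le k),\qquad\sum_{\tau\in\Sigma_n}\M(S_\tau)\le C\e^n\M(S).
\end{equation}
Suppose \(x\) lies in the support of \(Z_\sigma\) or \(S_\sigma\), and \(i\in\sigma\). Then \(g_i(x)=\min_lg_l(x)\le3\e\), so that \(d(x,p_i)\le3+\Lambda/\e\le D\). Hence, if the piece is not zero, the convex set \(\bigcap_{i\in\sigma}B(p_i,2D)\) contains its support and all the points \(p_i\), \(i\in\sigma\).

For \(\sigma=(i_0,\dots,i_j)\in\Sigma_j\), write \(\cC_\sigma=\cC_{p_{i_0}}\cdots\cC_{p_{i_j}}\), and let \(\sigma_a\) be \(\sigma\) with the entry \(i_a\) deleted. For the empty tuple, \(\cC_\emptyset\) is the identity. Iterating \eqref{eq:cone} gives
\begin{equation}\label{eq:join}
\p\,\cC_\sigma Y=\sum_{a=0}^j(-1)^a\cC_{\sigma_a}Y+(-1)^{j+1}\cC_\sigma\p Y.
\end{equation}
In particular the geodesic simplices \([\sigma]=\cC_\sigma1\) satisfy \(\p[\sigma]=\sum_a(-1)^a[\sigma_a]\). For \(0\le j\le k\) define
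\[
A_j=\sum_{\sigma\in\Sigma_j}\cC_\sigma Z_\sigma,\qquad B_j=\sum_{\sigma\in\Sigma_j}\sum_{a=0}^j(-1)^a\cC_{\sigma_a}Z_\sigma .
\]
Then \(B_0=Z\). Each cone multiplies mass by at most \(CD\), so by \eqref{eq:outcome}
\begin{equation}\label{eq:Aj}
\M(A_j)\le C\,D^{j+1}\e^j\M(Z)\le C\,D\,\Lambda^k\M(Z).
\end{equation}

We next compute the boundary of \(\sum_jA_j\). Let \(\sigma\in\Sigma_j\) and \(l\notin\sigma\), and let \(\tau\in\Sigma_{j+1}\) be the increasing rearrangement of \(\sigma l\). Then \(\sigma=\tau_a\) for some \(a\), and alternation gives
\begin{equation}\label{eq:alt}
T_{\sigma l}=(-1)^{j+1-a}\,T_\tau .
\end{equation}
For \(j<k\), equations \eqref{eq:pieces} and \eqref{eq:alt} show that \(\sum_\sigma\cC_\sigma\p Z_\sigma=(-1)^jB_{j+1}\). Thus \(\p A_j=B_j-B_{j+1}\) by \eqref{eq:join}. For \(\sigma\in\Sigma_k\) and \(\tau\in\Sigma_n\) the currents \(Z_\sigma\) and \(S_\tau\) have dimension zero. Let \(z_\sigma\) and \(s_\tau\) be their total multiplicities. By \eqref{eq:join},
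\[
\p A_k=B_k+(-1)^{k+1}\sum_{\sigma\in\Sigma_k}z_\sigma[\sigma].
\]
For \(\sigma\in\Sigma_k\) the current \(\p S_\sigma\) has total multiplicity zero. So \eqref{eq:pieces} yields \(z_\sigma=(-1)^k\sum_ls_{\sigma l}\), and then \eqref{eq:alt} yields \(\sum_\sigma z_\sigma[\sigma]=-\sum_\tau s_\tau\,\p[\tau]\). Summing over \(j\), we obtain
\begin{equation}\label{eq:zigzag}
Z=\p\sum_{j=0}^kA_j+(-1)^{k+1}\sum_{\tau\in\Sigma_n}s_\tau\,\p[\tau].
\end{equation}

If \(s_\tau\neq0\), the vertices \(x_0,\dots,x_n\) of \([\tau]\) are at mutual distance at most \(2D\). We have \([\tau]=f_\#\cur{Q}\) for the map
\[
f(t_1,\dots,t_n)=[x_0,[x_1,\dots[x_{n-1},x_n]_{t_n}\dots]_{t_2}]_{t_1},
\]
which is \(2D\)-Lipschitz in each variable. Therefore \(\Fill(\p[\tau])\le\varphi(2nD)\). Since \(|s_\tau|\le\M(S_\tau)\), the lemma follows from \eqref{eq:outcome}, \eqref{eq:Aj} and \eqref{eq:zigzag}.
\end{proof}

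\subsection{Refilling Lipschitz cubes}

The rank hypothesis enters the proof of Theorem \ref{thm:upper} only through the following lemma.

\begin{lem}\label{lem:thin}
Suppose \(\asrk X\le k\). For every \(\eta>0\) there is an integer \(K_0\) with the following property. If \(D\ge K_0\) and \(f:Q\to X\) is \(D\)-Lipschitz, then there exist an integer \(2\le K\le K_0\), a cube \(P\) in the subdivision of \(Q\) into \(K^n\) equal cubes, and a vector \(v\ne0\), such that \(2P\subset Q\) and
\[
d(f(x),f(y))\le\eta D/K\qquad\text{whenever }x,y\in2P\text{ and }x-y\in\R v.
\]
\end{lem}

\begin{proof}
If not, there are \(D_j\ge j\) and \(D_j\)-Lipschitz maps \(f_j\) for which no \(K\le j\) works. The pseudometrics \(d_j(x,y)=d(f_j(x),f_j(y))/D_j\) are bounded by \(|x-y|\). After passing to a subsequence they converge uniformly to a pseudometric \(d_\infty\). Kirchheim's theorem \cite{Ki}, applied to the quotient map of \(d_\infty\), gives an interior point \(x_0\) of \(Q\) and a seminorm \(s\) with
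\[
d_\infty(x,y)=s(x-y)+o(|x-x_0|+|y-x_0|).
\]
Choose \(\delta_i\to0\), and then \(j_i\) so large that \(\delta_iD_{j_i}\to\infty\) and \(|d_{j_i}-d_\infty|\le\delta_i^2\). If \(s\) were a norm, the maps \(x\mapsto f_{j_i}(x_0+\delta_ix)\) with \(r_i=\delta_iD_{j_i}\) would show that \(\asrk X\ge n\). So \(s(v)=0\) for some \(v\ne0\).

Take \(K\) large, and let \(P\) be a cube of the subdivision which contains \(x_0\). Then \(2P\subset Q\), and \(d_\infty(x,y)\le\eta/(2K)\) for all \(x,y\in2P\) with \(x-y\in\R v\). This \(K\) works for \(f_j\) when \(j\) is large, a contradiction.
\end{proof}

\begin{lem}\label{lem:power}
If \(\asrk X\le k\), there are \(A<\infty\) and \(0<\alpha<1\) such that \(\varphi(D)\le AD^{n-\alpha}\) for all \(D>0\).
\end{lem}

\begin{proof}
Put \(b=2+\sqrt n\). Fix \(\eta\), the reciprocal of an integer, with \(2nb^n\eta^{1/2}\le1/2\), and take \(K_0\) from Lemma \ref{lem:thin}. Choose \(0<\alpha\le1/2\) so small that
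\begin{equation}\label{eq:alpha}
K^n-\tfrac12\le K^{n-\alpha}\qquad\text{for }2\le K\le K_0.
\end{equation}
With \(A=K_0\), the claim holds for \(D\le K_0\) because \(\varphi(D)\le D^n\). By induction it is enough to prove it for a given \(D>K_0\), assuming it for all arguments up to \(D/2\).

Let \(f\) be \(D\)-Lipschitz, and let \(K\), \(P\) and \(v\) be as in Lemma \ref{lem:thin}. Normalize \(v\) so that \(v_i=1=\max_l|v_l|\) for some \(i\). Let \(w\) be the center of \(P\), and let \(\pi(x)=x-(x_i-w_i)v\) be the projection along \(v\) onto the hyperplane \(\{x_i=w_i\}\). Then \(\pi(P)\subset2P\) and \(\Lip\pi\le1+\sqrt n\). On \(P\) we have \(d(f,f\circ\pi)\le\eta D/K\). Define \(h:P\to X\) by
\[
h(x)=[f(x),f(\pi(x))]_{\chi(x)},\qquad\chi(x)=\min\{1,\,K\eta^{-1}\dist(x,\p P)\}.
\]
Then \(h=f\) on \(\p P\). The conical inequality gives
\[
\Lip h\le(1+\sqrt n)D+K\eta^{-1}\cdot\eta D/K=bD.
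\]

Divide \(P\) into cubes of side \(\eta/K\). On those which do not meet \(\p P\), the map \(h=f\circ\pi\) factors through a hyperplane, so it pushes their currents forward to zero. At most \(2n\eta^{1-n}\) of them meet \(\p P\). We fill the boundaries of these small cubes under \(h\), and the boundaries of the \(K^n-1\) cubes other than \(P\) under \(f\). Since \(b\eta\le1\), the inductive hypothesis applies, and
\begin{align*}
\Fill(\p f_\#\cur{Q})&\le(K^n-1)\,\varphi(D/K)+2n\eta^{1-n}\varphi(b\eta D/K)\\
&\le A(D/K)^{n-\alpha}\bigl(K^n-1+2nb^n\eta^{1-\alpha}\bigr)\\
&\le A(D/K)^{n-\alpha}\bigl(K^n-\tfrac12\bigr).
\end{align*}
By \eqref{eq:alpha} this is at most \(AD^{n-\alpha}\).
\end{proof}

\section{Minimizing sequences}\label{sec:min}

An arbitrary member of a minimizing sequence may have long thin parts, and then no bound on \(N\) in Lemma \ref{lem:proj} is available. The same is true of the cycle itself. In this section we remove such parts from both.

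\begin{lem}[Lower density bound]\label{lem:density}
Let \(T\in\I_m(X)\) with \(m\ge1\), let \(x\in\spt T\), and suppose \(B(x,1)\) is disjoint from \(\spt\p T\). Put \(a(r)=\|T\|(B(x,r))\) and let \(c_0>0\). Suppose that for almost every \(r<1\) with \(a(r)<c_0\),
\begin{equation}\label{eq:quasi}
a(r)\le3\,\M(W)\quad\text{for all }W\in\I_m(X)\text{ with }\p W=\p(T\res B(x,r)).
\end{equation}
Then \(a(1)\ge c\), where \(c>0\) depends only on \(m\) and \(c_0\).
\end{lem}

\begin{proof}
We may assume \(a(1)<c_0\). For almost every \(r<1\), the boundary of \(T\res B(x,r)\) is a slice of mass at most \(a'(r)\), and \(a(r)>0\). If \(m\ge2\), then \eqref{eq:iso} and \eqref{eq:quasi} give \(a\le3\kappa_{m-1}(a')^{m/(m-1)}\). If \(m=1\), the slice cannot vanish, as otherwise \(W=0\) would violate \eqref{eq:quasi}, and so \(a'\ge1\). In both cases \((a^{1/m})'\) is bounded below almost everywhere by a positive constant. Since \(a\) is nondecreasing, the result follows by integration.
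\end{proof}

\begin{lem}\label{lem:regular}
For every cycle \(Z\in\I_k(X)\) there exist a cycle \(Z'\in\I_k(X)\) and \(S\in\I_n(X)\) with \(\p S=Z'\), such that
\begin{enumerate}[(a)]
\item \(\M(Z')+\Fill(Z-Z')\le\M(Z)\);
\item \(\M(S)\le2\Fill(Z')\);
\item \(\spt S\) is covered by at most \(C(1+\M(Z))^2\) balls of radius \(3\).
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:iso}, the function \(F(Y)=\M(Y)+\Fill(Z-Y)\) is continuous on the space of \(k\)-cycles. Apply Ekeland's principle with starting point \(Z\) and \(\delta=1/4\). This gives a cycle \(Z'\) satisfying (a).

Choose \(c_0\) with \(\kappa_k(2c_0)^{1/k}\le1/4\). We check \eqref{eq:quasi} for \(Z'\) and a ball \(B\) with \(a=\|Z'\|(B)<c_0\). Let \(w=\M(W)\); we may assume \(w<a\). The cycle \(Y=Z'\res B-W\) has mass at most \(a+w\le2c_0\), so \(\Fill(Y)\le(a+w)/4\). Comparing \(Z'\) with \(Z'-Y\) gives
\[
0\le-a+w+\tfrac14(a+w)+\tfrac14(a+w),
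\]
that is, \(a\le3w\). By Lemma \ref{lem:density}, \(\|Z'\|(B(x,1))\ge c\) for all \(x\in\spt Z'\).

If \(Z'=0\), take \(S=0\). Otherwise \(\Fill(Z')>0\). Apply Ekeland's principle to the mass on the space of fillings of \(Z'\), with \(\delta=1/2\), starting from a filling of mass at most \(2\Fill(Z')\). The resulting current \(S\) satisfies (b). Let \(B\) be a ball disjoint from \(\spt Z'\), and define \(a\) and \(w\) as before with \(S\) in place of \(Z'\). Comparing \(S\) with \(S-S\res B+W\) gives \(0\le-a+w+(a+w)/2\), which is again \eqref{eq:quasi}. Hence \(\|S\|(B(x,1))\ge c\) for all \(x\in\spt S\) with \(\dist(x,\spt Z')>1\).

Take a maximal set of points at mutual distance greater than \(2\) in \(\spt Z'\), and another in \(\{x\in\spt S:\dist(x,\spt Z')>1\}\). By the two density bounds, these sets have at most \((\M(Z')+\M(S))/c\) points in total. The balls of radius \(3\) about them cover \(\spt S\). Finally \(\M(S)\le2\kappa_k\M(Z)^{1+1/k}\) by (a), (b) and \eqref{eq:iso}, and (c) follows.
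\end{proof}

\begin{thm}\label{thm:absorb}
Suppose \(0<\alpha<1\) and \(\varphi(D)\le AD^{n-\alpha}\) for all \(D\ge1\). Then every cycle \(Z\in\I_k(X)\) satisfies
\[
\Fill(Z)\le C(k,A,\alpha)\,\M(Z)\log^{k+n/\alpha}\bigl(2+\M(Z)\bigr).
\]
\end{thm}

\begin{proof}
Take \(Z'\) and \(S\) from Lemma \ref{lem:regular}. By (c), we can apply Lemma \ref{lem:proj} to \(S\) with \(1\le\Lambda\le C\log(2+\M(Z))\). Using (a) and (b), we find that for all \(D\ge6\Lambda\),
\[
\Fill(Z')\le C\,D\,\Lambda^k\M(Z)+C\,A\,\Lambda^nD^{-\alpha}\Fill(Z').
\]
Choose \(D=\max\{6\Lambda,(2CA\Lambda^n)^{1/\alpha}\}\). The last term is then at most \(\frac12\Fill(Z')\), which is finite. Thus
\[
\Fill(Z')\le C(k,A,\alpha)\,\Lambda^{k+n/\alpha}\,\M(Z).
\]
By (a), \(\Fill(Z)\le\M(Z)+\Fill(Z')\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Lemma \ref{lem:power} and Theorem \ref{thm:absorb} give the desired inequality with some exponent \(q_0\) which depends on \(X\). We feed this back into the definition of \(\varphi\). If \(f:Q\to X\) is \(D\)-Lipschitz, then \(\M(\p f_\#\cur{Q})\le2nD^{n-1}\). Therefore
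\[
\varphi(D)\le C(X,k)\,D^{n-1}\log^{q_0}(2+D)\qquad\text{for }D\ge1.
\]
So the hypothesis of Theorem \ref{thm:absorb} holds for every \(\alpha<1\), with \(A\) depending on \(X\), \(k\) and \(\alpha\). As \(\alpha\to1\), the exponent \(k+n/\alpha\) tends to \(2k+1\).
\end{proof}

\section{Failure of the linear inequality}

Let \(k\ge2\). There are closed, connected, oriented hyperbolic \(k\)-manifolds \(Y_j\), with injectivity radii \(\pi L_j\), such that
\begin{equation}\label{eq:sys}
\vol Y_j\to\infty\qquad\text{and}\qquad L_j\ge c\log\vol Y_j .
\end{equation}
Principal congruence covers of a compact arithmetic hyperbolic manifold of simplest type have this property; see \cite{BS} for \(k=2\) and \cite{Mu} in general. Passing to orientation covers preserves it.

The rescaled manifold \(L_j^{-1}Y_j\) has negative curvature and injectivity radius \(\pi\). It is therefore a CAT(1) space, and the Euclidean cone over it is CAT(0) \cite[II.4.16 and II.3.14]{BH}. Let \(X_j\) be the closed ball of radius \(L_j\) about the apex. This is a compact Hadamard space of dimension \(k+1\), with distance
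\begin{equation}\label{eq:dist}
d\bigl((r,y),(r',y')\bigr)^2=(r-r')^2+4rr'\sin^2(\theta/2),\qquad\theta=\min\{\pi,\ d_{Y_j}(y,y')/L_j\}.
\end{equation}
Away from the apex it carries the Riemannian metric \(dr^2+(r/L_j)^2g_{Y_j}\). The point of stopping at radius \(L_j\) is that every level set of \(r\) then has curvature at most \(-1\).

Let \(X\) be obtained from the ray \([0,\infty)\) by attaching the apex of \(X_j\) at the point \(j\). Then \(X\) is a proper Hadamard space \cite[II.11]{BH} of dimension \(k+1\). Let \(u\) be the distance to the ray, so that \(u=r\) on \(X_j\).

\begin{lem}
\(\asrk X=2\).
\end{lem}

\begin{proof}
The space \(X_j\) contains a flat sector of angle \(1\) and radius \(L_j\), so \(\asrk X\ge2\). Suppose that \(f_i:[0,1]^3\to X\) and \(r_i\to\infty\) are as in Definition \ref{def:rank}. If \(r_i^{-1}\sup(u\circ f_i)\) tended to zero along a subsequence, a normed \(3\)-cube would embed isometrically in \(\R\). So there are \(\delta>0\) and points \(x_i\) such that \(t_i=u(f_i(x_i))\ge\delta r_i\) for large \(i\). After restricting \(f_i\) to a subcube of fixed small size containing \(x_i\), we may assume that its image lies in \(B(f_i(x_i),t_i/10)\).

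This ball is contained in a single \(X_j\), where \(t_i\le L_j\). Its projection to \(Y_j\) lies in a ball of radius \(L_j/5\), which is isometric to a ball in \(\Hy^k\). By \eqref{eq:dist}, the ball \(B(f_i(x_i),t_i/10)\) is therefore bi-Lipschitz equivalent, with a universal constant, to a subset of \(\R\times\lambda_i\Hy^k\), where \(\lambda_i=t_i/L_j\le1\).

Divide all distances by \(r_i\) and take an ultralimit. Since \(\lambda_i/r_i\to0\), the spaces \((\lambda_i/r_i)\Hy^k\) converge to an \(\R\)-tree \(\mathcal T\). We obtain a bi-Lipschitz embedding of a \(3\)-cube in \(\R\times\mathcal T\). This is impossible, because compact subsets of \(\R\times\mathcal T\) have topological dimension at most two.
\end{proof}

Let \(Z_j\) be the fundamental cycle of the outer boundary \(\{L_j\}\times Y_j\) of \(X_j\). Its mass is \(\vol Y_j\).

\begin{lem}\label{lem:calib}
\(\Fill(Z_j)\ge\dfrac{L_j}{k+1}\,\M(Z_j)\).
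\end{lem}

\begin{proof}
Let \(S\in\I_{k+1}(X)\) satisfy \(\p S=Z_j\). Collapsing the rest of \(X\) to the apex of \(X_j\) is a \(1\)-Lipschitz retraction, so we may assume that \(S\) is supported in \(X_j\). By \eqref{eq:half}, for almost every \(r\in(0,L_j)\),
\[
\p(S\res\{u>r\})=Z_j-\langle S,u,r\rangle .
\]
The projection \(\Pi:X_j\cap\{u\ge r\}\to Y_j\) is Lipschitz. It sends \(S\res\{u>r\}\) to zero, since \(Y_j\) is a manifold of dimension \(k\). Hence \(\Pi_\#\langle S,u,r\rangle=\cur{Y_j}\).

On sufficiently small subsets of \(\{u=r\}\), the Lipschitz constant of \(\Pi\) is as close as we like to \(L_j/r\). It follows that \(\M(\langle S,u,r\rangle)\ge(r/L_j)^k\vol Y_j\). By \eqref{eq:coarea},
\[
\M(S)\ge\int_0^{L_j}(r/L_j)^k\vol Y_j\,dr=\frac{L_j}{k+1}\,\M(Z_j).\qedhere
\]
\end{proof}

Lemma \ref{lem:calib} and \eqref{eq:sys} give \(\Fill(Z_j)\ge c\,\M(Z_j)\log\M(Z_j)\), with \(\M(Z_j)\to\infty\). This proves Theorem \ref{thm:lower}.

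\end{document}
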